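\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Nothing beyond $Z$]{Nothing beyond $Z$: a finite basis for the locally finite groups of exponent $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1987 Sapir described the inherently nonfinitely based varieties of semigroups, up to one question: can a locally finite variety of groups be inherently nonfinitely based? We show that it cannot. For every $n$ there is a $d$ such that a group of exponent $n$ is locally finite as soon as its $d$-generator subgroups are finite. Thus the Kostrikin variety of all locally finite groups of exponent dividing $n$ has a finite identity basis. It follows that a locally finite variety of semigroups is inherently nonfinitely based exactly when it contains the Zimin word semigroup $S(\bz_\infty)$. The main step is to find sandwich elements in every prime locally finite $p$-group of finite exponent.
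\end{abstract}

\maketitle

A locally finite variety is \emph{inherently nonfinitely based} if it lies in no finitely based locally finite variety. Its local finiteness is then a consequence of its identities, but not of any finite number of them. The six element monoids ${\bf B}_2^1$ and ${\bf A}_2^1$ both generate such varieties, and Sapir \cite{sap,sap2} found that they do so for the same reason. Put $\bz_0=x_0$ and $\bz_{k+1}=\bz_kx_{k+1}\bz_k$. Let $S(\bz_\infty)$ be the Rees quotient of the free semigroup on $x_0,x_1,\dots$ whose nonzero elements are the factors of these \emph{Zimin words}. Then $S(\bz_\infty)$ generates an inherently nonfinitely based variety, and every inherently nonfinitely based variety generated by a finite semigroup contains it. Jackson and Zhang \cite{jaczha} followed the descent from ${\bf A}_2^1$ through ${\bf B}_2^1$ to the Zimin words, and found a continuum of varieties at each stage.

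Is $S(\bz_\infty)$ the only obstruction among \emph{all} locally finite varieties of semigroups? Sapir showed that any other obstruction must be a variety of groups, and left open whether there is one \cite{sap2}. The question is recorded as unresolved in \cite{jaczha}.

For groups this is a problem of Burnside type. By Zelmanov's solution of the restricted Burnside problem \cite{zel1,zel2}, the locally finite groups satisfying $x^n\approx 1$ form a variety, the \emph{Kostrikin variety} $\mathbb{K}_n$. Every locally finite variety of groups lies in some $\mathbb{K}_n$. By Novikov and Adian \cite{novadi}, the law $x^n\approx1$ does not in general define $\mathbb{K}_n$, and Sapir's question becomes whether finitely many further laws are enough. The closest earlier result known to us is Zelmanov's positive answer for prime exponent \cite{zel3}. Our first main result covers every exponent.

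\begin{thm}[Groups]\label{thm:G}
Let $n$ be a positive integer.
\begin{enumerate}
\item There is a number $d$ such that every group of exponent dividing $n$ whose $d$-generator subgroups are finite is locally finite.
\item The variety $\mathbb{K}_n$ is finitely based.
\end{enumerate}
In particular, no locally finite variety of groups is inherently nonfinitely based.
\end{thm}

The bound on the exponent is essential: for every $d$, Golod \cite{gol} constructed an infinite finitely generated $p$-group whose $d$-generator subgroups are all finite. Combined with Sapir's work, Theorem \ref{thm:G} completes the description for semigroups.

\begin{thm}[Semigroups]\label{thm:S}
A locally finite variety of semigroups is inherently nonfinitely based if and only if it contains $S(\bz_\infty)$.
\end{thm}

Both theorems rest on a statement about the structure of locally finite groups. Call a nontrivial group \emph{prime} if no two nontrivial normal subgroups (equal or not) centralise each other. Call an element $c$ a \emph{$t$-sandwich} if, for each $r\leq t$, any $r$ conjugates of $c$ generate a nilpotent subgroup of class at most $r$.

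\begin{thm}[Sandwiches]\label{thm:sand}
For every $t$, every prime locally finite $p$-group of finite exponent contains a $t$-sandwich other than $1$.
\end{thm}

The plan of first finding sandwiches and then proving that they generate something locally nilpotent is Kostrikin's, and was designed for Lie algebras \cite{kos}. Its second half has been carried over to groups by Jabara and Traustason \cite{jabtra} and by Hadjievangelou and Traustason \cite{hadtra}. Theorem \ref{thm:sand} supplies the first half. The difficulty is that a relation in an associated Lie ring holds in the group only modulo longer commutators, while the relations defining a sandwich must hold exactly. We therefore work in a quotient of the group algebra. The solution of the restricted Burnside problem is used rather than reproved, and because we use ultraproducts we obtain no explicit value of $d$.

\section{Preliminaries: groups and augmentation ideals}\label{sec:prelim}

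We write $x^g=g^{-1}xg$, $[x,g]=x^{-1}x^g$ and $[x,g,h]=[[x,g],h]$. The terms of the lower central series are $\gamma_1,\gamma_2,\dots$, and $\langle a\rangle^G$ is the normal closure of $a$ in $G$. For standard group theory see \cite{rob}. Ultraproducts are taken over a fixed nonprincipal ultrafilter on $\mathbb{N}$.

A nontrivial group is prime if and only if for all $a,b\neq1$ there is $g$ with $[a,b^g]\neq1$. So being prime is a first order property, as is being a $t$-sandwich. In a prime group, two nontrivial normal subgroups intersect nontrivially, and no nontrivial normal subgroup is soluble.

We use the following known results.
\begin{enumerate}
\item[(K1)] (Zelmanov \cite{zel1,zel2}, with \cite{halhig} and the classification of finite simple groups.) The order of a finite $k$-generator group of exponent dividing $n$ is bounded in terms of $k$ and $n$. Hence if each $G_d$ has exponent dividing $n$ and has all its $d$-generator subgroups finite, then the ultraproduct of the $G_d$ is locally finite.
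\item[(K2)] (Hall and Higman \cite{halhig}, with the classification; see also \cite{khushu}.) Every finite group of exponent dividing $n$ has a normal series, of length bounded in terms of $n$, in which each factor has prime power order or is a direct product of nonabelian simple groups. Only finitely many finite simple groups have exponent dividing $n$, and every finite simple group is $2$-generated.
\item[(K3)] (Oates and Powell \cite{oatpow}.) Every finite group generates a finitely based variety.
\item[(K4)] (Hadjievangelou and Traustason \cite[Theorem 1.2]{hadtra}.) In any group, the normal closure of a $3$-sandwich is locally nilpotent. In \cite{hadtra}, $3$-sandwiches are called \emph{strong left $3$-Engel elements}.
\item[(K5)] (Sapir \cite{sap}.) A finitely based periodic variety of semigroups is locally finite if and only if its groups are locally finite and it satisfies an identity $\bz_k\approx\bw$ with $\bw\neq\bz_k$.
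\end{enumerate}

Let $\F$ be the field with $p$ elements, and let $\F G$ denote the group algebra of $G$. If $x$ lies in an elementary abelian $p$-subgroup normalised by $K$, then conjugation defines $x^u$ for each $u\in\F K$. For example, $x^{g-1}=[x,g]$.

When $T$ is a group of units in some $\F$-algebra, we write $\F[T]$ for the span of $T$ in that algebra, and $\Delta(T)$ for the span of $\{g-1\mid g\in T\}$. A product of subspaces means the span of the products of their elements. The following facts will be used without comment.
\begin{itemize}
\item If $R$ is normal in $T$, then $\Delta(R)\F[T]=\F[T]\Delta(R)$ is an ideal of $\F[T]$, whose $e$th power is $\Delta(R)^e\F[T]$.
\item If $g\in\gamma_d(T)$, then $g-1\in\Delta(T)^d$. If $T$ is a finite $p$-group, then $\Delta(T)^{|T|}=0$.
\item If ideals $I_1,\dots,I_k$ satisfy $I_i^{e_i}=0$, then $(I_1+\dots+I_k)^e=0$ for $e=1+\sum_i(e_i-1)$.
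\end{itemize}

\section{From exponent $n$ to prime powers via simple groups}

A failure of Theorem \ref{thm:G} will produce a sequence of groups as in the next lemma.

\begin{lem}\label{lem:reduce}
Let $G_1,G_2,\dots$ be infinite finitely generated simple groups of exponent dividing $n$ whose ultraproduct $G$ is locally finite. Then $G$ is a prime $p$-group for some prime $p$.
\end{lem}
\begin{proof}
Each $G_d$ is prime, so $G$ is prime. Suppose first that $G$ has a nontrivial normal $p$-subgroup, and let $q$ be the largest power of $p$ dividing $n$. In any group of exponent dividing $n$, the definable set
\[
\{a\mid (ag)^q=1\text{ for all $g$ with }g^q=1\}
\]
is a normal subgroup of exponent dividing $q$, and it contains every normal $p$-subgroup. It is nontrivial in $G$, and so equals $G_d$ for almost all $d$. Thus $G$ is a $p$-group.

Now assume that $G$ has no nontrivial normal $p$-subgroup for any $p$. We will reach a contradiction. Observe that a nontrivial group in a product of varieties has a nontrivial characteristic subgroup in one of the factors, namely the last nontrivial term of the corresponding verbal series. By (K2), all finite groups of exponent dividing $n$ lie in a single finite product of varieties, each of which has prime power exponent or is generated by a nonabelian finite simple group. This product contains the locally finite group $G$. So there is a nonabelian finite simple group $S$ whose variety contains a nontrivial normal subgroup $N_0$ of $G$. Choose $S$ of least possible order.

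Let $\mathbb{U}$ be the variety generated by the proper subgroups of $S$. It lies in a product of varieties generated by simple groups smaller than $S$, so $N_0\notin\mathbb{U}$. Choose $a\neq1$ in the verbal subgroup $\mathbb{U}(N_0)$, and put $N=\langle a\rangle^G$. A finite subgroup $F$ of $N_0$ is a quotient of a subgroup $F_1$ of a finite direct power of $S$. Each projection of $\mathbb{U}(F_1)$ is trivial or equal to $S$, so $\mathbb{U}(F_1)$ is a direct power of $S$. The same follows for $\mathbb{U}(F)$ and for its normal subgroup $N\cap\mathbb{U}(F)$.

Thus $N$ is a directed union of finite direct powers of $S$. Every nontrivial homomorphism $N\to S$ is therefore onto. These homomorphisms separate the points of $N$, because an inverse limit of nonempty finite sets is nonempty. Let $\mathcal{M}$ be the set of their kernels, and let $W$ consist of the elements of $G$ that normalise every member of $\mathcal{M}$. Then $W$ is normal in $G$ and contains $N$. As $C_G(N)=1$, the group $W$ embeds in $\prod_{M\in\mathcal{M}}\Aut(N/M)$. So $W$ lies in the variety $\mathbb{W}$ generated by $\Aut S$.

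We claim that, with $k=|S|^n$,
\begin{equation}\label{eq:W}
W=\{g\in G\mid \langle g,a^{y_1},\dots,a^{y_k}\rangle\in\mathbb{W}\text{ for all }y_1,\dots,y_k\in G\}.
\end{equation}
The inclusion from left to right is clear. If $g\notin W$, then some $M\in\mathcal{M}$ has an orbit of size $r$ under $\langle g\rangle$, with $2\leq r\leq n$. The quotient of $N$ by the intersection of this orbit is $S^r$, and $g$ permutes its factors transitively. It is generated by the images of at most $k$ conjugates of $a$. Together with $g$, these conjugates generate a finite group with a chief factor $S^r$. But a finite member of $\mathbb{W}$ is a section of a finite direct power of $\Aut S$, so its chief factors have order at most $|\Aut S|$. This is less than $|S|^2$, as $S$ is $2$-generated. So \eqref{eq:W} holds.

The free $(k+1)$-generator group of $\mathbb{W}$ is finite, hence finitely presented, so \eqref{eq:W} is a first order definition of $W$ with parameter $a$. By (K3), the assertion that it defines a nontrivial normal subgroup lying in $\mathbb{W}$ is also first order. Hence almost all of the simple groups $G_d$ lie in the locally finite variety $\mathbb{W}$, which is absurd.
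\end{proof}

\section{From exponential to subexponential growth via $(x-1)^q\approx 0$}

We now begin the proof of Theorem \ref{thm:sand}, which has the following structure.
\begin{enumerate}
\item A group of bounded exponent built from $k$ layers, each with an augmentation ideal of small nilpotency index, has class subexponential in $k$ (Lemma \ref{lem:growth}).
\item In a prime group there are many such layers. Since adding layers cannot keep doubling the class, some element behaves as a sandwich towards all ``sufficiently small'' elements (Lemmas \ref{lem:tower} and \ref{lem:basic}).
\item From elements of this kind we obtain genuine sandwiches (Section \ref{sec:sand}).
\end{enumerate}
This section deals with the first point. Algebras are associative and have an identity element. We write $a*b=ab-ba$, and
\[
s_\nu(a_1,\dots,a_\nu)=\sum_{\pi\in\operatorname{Sym}(\nu)}a_{\pi(1)}\cdots a_{\pi(\nu)}.
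\]
The idea of using $s_\nu=0$ to move letters past a value of $s_{\nu-1}$, and then inducting on $\nu$, is familiar from Higman's proof of the Nagata--Higman theorem \cite{hig} and from \cite{zel1}.

\begin{lem}\label{lem:slope}
Let $\fh$ and $\fl$ be subspaces of an algebra with $\fl*\fh\subseteq\fl$ and $\fl*\fl\subseteq\fl$, and let $U$ be the subalgebra generated by $1$ and $\fh$. Suppose that $\fh^\ell=0$ and $\fl\,\fh^r\subseteq\fh U\fl$, where $\ell,r\geq1$. If a product, in any order, of $d$ elements of $\fh$ and $i$ elements of $\fl$ is nonzero, then
\[
d\leq 2ri+(r+1)(\ell-1).
\]
\end{lem}
\begin{proof}
Note that $\fl U=U\fl$. Put $\fl_0=\fl$ and $\fl_{a+1}=\fl_a*\fh$. Expanding commutators gives $\fl_r\subseteq\fl\,\fh^r+\fh U\fl\subseteq\fh U\fl$. Consider expressions
\[
vx_1\cdots x_k\qquad\text{with } j,k\geq0,\quad v\in\fh^jU,\quad x_t\in\fl_{a_t},\quad 0\leq a_t<r.
\]
Say that $x_t$ has \emph{cost} $2r-a_t$, and that the \emph{weight} of the expression is $(r+1)j$ minus the sum of the costs. Let $F_w$ be the span of the expressions of weight at least $w$. Then $1\in F_0$ and $F_w\fl\subseteq F_{w-2r}$, while $F_w=0$ for $w>(r+1)(\ell-1)$. It therefore suffices to show that $F_w\fh\subseteq F_{w+1}$.

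For $h\in\fh$ we have
\[
vx_1\cdots x_kh=vhx_1\cdots x_k+\sum_t vx_1\cdots x_{t-1}(x_t*h)x_{t+1}\cdots x_k.
\]
The first term gains weight $r+1$, and a term with $a_t<r-1$ gains weight $1$. Suppose that $a_t=r-1$, so that $x_t$ has cost $r+1$ and $x'=x_t*h$ lies in $\fl_r$. Move $x'$ to the left until it is next to $v$. In each commutator term that this creates, two factors of cost at least $r+1$ have been replaced by one factor of cost $2r$. Such a term gains weight at least $2$. In the remaining term we have $vx'\in\fh^{j+1}U\fl$, and the gain is $(r+1)+(r+1)-2r=2$.
\end{proof}

\begin{lem}\label{lem:lie}
Let $\nu,\sigma,e\geq1$ and $k=\sigma^\nu$. Let $L_1,\dots,L_k$ be subspaces of an algebra such that $L_j^e=0$ and $L_i*L_j\subseteq L_j$ whenever $i\leq j$. If $s_\nu$ vanishes on $L=L_1+\dots+L_k$, then $L^\ell=0$ for $\ell=(6e)^{\nu\sigma^{\nu-1}}$.
\end{lem}
\begin{proof}
Fix $e$, and for now let $k$ be arbitrary. Within the subalgebra generated by $L$, the ideal generated by $L_k$ has $e$th power zero. Factoring it out and using induction on $k$ gives $L^{e^k}=0$. So there is a least positive integer $\ell_\nu(k)\leq e^k$ such that the hypotheses imply $L^{\ell_\nu(k)}=0$. Clearly $\ell_1(k)=1$.

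Let $\nu\geq2$, and put $\mu=\sigma^{\nu-1}$ and $r=\ell_{\nu-1}(\mu)$. For $k>\mu$, set
\[
\fh=L_1+\dots+L_\mu,\qquad \fl=L_{\mu+1}+\dots+L_k,
\]
and define $U$ as in Lemma \ref{lem:slope}. Then $\fh^{e^\mu}=0$. By the definition of $r$, the space $\fh^r$ lies in the ideal of $U$ generated by the values of $s_{\nu-1}$ on $\fh$. For $x\in\fl$ and $h_1,\dots,h_{\nu-1}\in\fh$, the equation $s_\nu(x,h_1,\dots,h_{\nu-1})=0$ shows that $x\,s_{\nu-1}(h_1,\dots,h_{\nu-1})\in\fh U\fl$. As $\fl U=U\fl$, it follows that $\fl\,\fh^r\subseteq\fh U\fl$.

A product with $i$ factors from $\fl$ and the rest from $\fh$ lies in $U\fl^i$. If it is nonzero, then $i<\ell_\nu(k-\mu)$. Lemma \ref{lem:slope} now gives
\[
\ell_\nu(k)\leq 3r\bigl(\ell_\nu(k-\mu)+e^\mu\bigr).
\]
Starting from $\ell_\nu(\mu)\leq e^\mu$, we obtain $\ell_\nu(\sigma\mu)\leq(6r)^\sigma e^\mu\leq r^\sigma(6e)^\mu$. By induction on $\nu$ we have $r^\sigma\leq(6e)^{(\nu-1)\mu}$, and the result follows.
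\end{proof}

\begin{lem}\label{lem:growth}
Let $q$ be a power of $p$, and let $T$ be a finite group of units in an $\F$-algebra, of exponent dividing $q$. Suppose that $T=B_1\cdots B_k$ with $k=\sigma^q$, where the $B_j$ are subgroups, $B_i$ normalises $B_j$ for $i\leq j$, and $\Delta(B_j)^e=0$. Then $T$ has nilpotency class less than $(6e)^{qk/\sigma}$.
\end{lem}
\begin{proof}
Write $\Delta=\Delta(T)$, and work in the graded algebra $\bigoplus_{d\geq0}\Delta^d/\Delta^{d+1}$, where $\Delta^0=\F[T]$. Let $L_j$ be spanned by the elements $(y-1)+\Delta^{d+1}$ with $d\geq1$, $y\in B_j$ and $y-1\in\Delta^d$. Then $L_j^e=0$. The equation $(x-1)*(y-1)=yx([x,y]-1)$ shows that $L_i*L_j\subseteq L_j$ for $i\leq j$.

Let $g_i=1+a_i\in T$ with $a_i\in\Delta^{d_i}$ and $d_i\geq1$, for $1\leq i\leq q$. Since $(g-1)^q=g^q-1=0$ for all $g\in T$, we have
\[
\sum_{I\subseteq\{1,\dots,q\}}(-1)^{q-|I|}\Bigl(\prod_{i\in I}(1+a_i)-1\Bigr)^q=0,
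\]
with the products taken in increasing order. On expansion, only monomials involving every $a_i$ survive. Those of length $q$ sum to $s_q(a_1,\dots,a_q)$, and the others lie in $\Delta^{d_1+\dots+d_q+1}$. Hence $s_q$ vanishes on $L=\sum_jL_j$.

As $L$ contains $\Delta/\Delta^2$, Lemma \ref{lem:lie} gives $\Delta^\ell=\Delta^{\ell+1}$ for $\ell=(6e)^{qk/\sigma}$. But $\Delta$ is nilpotent, so $\Delta^\ell=0$ and $\gamma_\ell(T)=1$.
\end{proof}

\section{From towers to small subgroups}

In this section and the next, $G$ is a prime locally finite $p$-group of exponent exactly $q$. For a finite subgroup $K$ of $G$, define
\[
V(K)=\{[y,h^{q/p}]\mid h\in K,\ y\text{ lies in an elementary abelian normal subgroup of }K\}.
\]
This set contains $1$, and is closed under inversion and under conjugation by $K$. Each of its elements has elementary abelian normal closure in $K$, and is a product of two $(q/p)$th powers of elements of $K$. A \emph{tower over $K$} is a finite sequence $x_1,\dots,x_s$, together with finite subgroups $K\leq K_1\leq\dots\leq K_s$ such that $x_i\in V(K_i)$ for each $i$. A tower can always be lengthened by appending copies of $1$.

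Let $\fn$ be the set of all $u\in\F G$ for which there is a finite subgroup $K$ with $u\in\F K$ and
\[
x^u=1\quad\text{for all finite subgroups $K'\geq K$ and all $x\in V(K')$}.
\]
Since $G$ is locally finite and $V(K')$ is invariant under $K'$, this is an ideal of $\F G$. The next lemma allows us to regard $G$ as a group of units of $\F G/\fn$.

\begin{lem}\label{lem:faithful}
If $g-1\in\fn$, then $g=1$.
\end{lem}
\begin{proof}
Let $N_1=\{g\mid g-1\in\fn\}$, and let $N_2$ be the subgroup generated by all $(q/p)$th powers. Both are normal in $G$, and $N_2\neq1$. As $G$ is prime, it suffices to show that $N_1\cap N_2$ is soluble. We bound the derived length of an arbitrary finite subgroup $F$ of $N_1\cap N_2$.

Choose a finite subgroup $K$ so large that $F$ centralises $V(K)$ and lies in $K_0=\langle h^{q/p}\mid h\in K\rangle$. Let $B$ be a maximal abelian normal subgroup of $K$, so that $C_K(B)=B$, and put $\Omega_i=\{y\in B\mid y^{p^i}=1\}$. The subgroup $[\Omega_1,K_0]$ is generated by elements of $V(K)$. So $F$ centralises both $[\Omega_1,K_0]$ and $\Omega_1/[\Omega_1,K_0]$, and the derived subgroup $F'$ centralises $\Omega_1$. Each $\Omega_{i+1}/\Omega_i$ embeds in $\Omega_1$ as a $K$-module, by a power map. Thus $F'$ stabilises the series $1=\Omega_0\leq\dots\leq\Omega_\kappa=B$, where $q=p^\kappa$. It follows that $\gamma_\kappa(F')\leq C_K(B)=B$, and the derived length of $F$ is bounded in terms of $q$.
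\end{proof}

The proof of the following lemma is Dedekind's argument for the independence of characters.

\begin{lem}\label{lem:dedekind}
If $h\in G$ normalises an elementary abelian subgroup $M$ of $G$, then $\Delta([M,h^{q/p}])^{q-1}=0$ in $\F G/\fn$.
\end{lem}
\begin{proof}
If $g$ normalises an elementary abelian subgroup containing $x$, then $(gx)^i=g^ix^{1+g+\dots+g^{i-1}}$. Taking $i=q$ shows that $1+g+\dots+g^{q-1}\in\fn$ for every $g\in G$.

Define endomorphisms of $M$ by $\chi_i(x)=x^{1+h+\dots+h^{i-1}}$, with $\chi_0(x)=1$. Applying the previous paragraph to the element $hx$ gives $\sum_{i=0}^{q-1}h^i\chi_i(x)=0$ in $\F G/\fn$, for all $x\in M$. Now suppose that a relation $\sum_{i=0}^ja_i\chi_i(x)=0$ holds for all $x\in M$, and let $y_j\in M$. Substitute $y_jx$ for $x$, and subtract the original relation multiplied on the right by $\chi_j(y_j)$. This gives the shorter relation
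\[
\sum_{i=0}^{j-1}a_i\bigl(\chi_i(y_j)-\chi_j(y_j)\bigr)\chi_i(x)=0.
\]
After $q-1$ steps we reach $\prod_{j=1}^{q-1}(1-\chi_j(y_j))=0$, for arbitrary $y_1,\dots,y_{q-1}\in M$.

It remains to see that $\chi_j(M)\supseteq[M,h^{q/p}]$ for $1\leq j<q$. Let $p^a\leq q/p$ be the largest power of $p$ dividing $j$. Then $1+h+\dots+h^{j-1}$ is $(h-1)^{p^a-1}$ times a unit of the local ring $\F\langle h\rangle$, and so it divides $(h-1)^{q/p}=h^{q/p}-1$.
\end{proof}

\begin{lem}\label{lem:tower}
For every $s\geq1$ there are a finite subgroup $K$ and an element $b\neq1$ of $K$ such that $(b-1)x_1\cdots x_s(b-1)\in\fn$ for every tower $x_1,\dots,x_s$ over $K$.
\end{lem}
\begin{proof}
Suppose that this fails for some $s$. Since $1\notin\fn$, there is a tower consisting of one element $x_1\neq1$. Assume that we have a tower $x_1,\dots,x_k$, with last subgroup $K_k$, and an element $b\neq1$ of $\gamma_d(\langle x_1,\dots,x_k\rangle)$. By our supposition there is a tower $x_{k+1},\dots,x_{k+s}$ over $K_k$ whose product $g$ satisfies $u=(b-1)g(b-1)\notin\fn$. By the definition of $\fn$, the tower can be extended by one further element $x$ with
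\[
1\neq x^u=[[x,b]^g,b]\in\gamma_{2d}(\langle x_1,\dots,x_{k+s},x\rangle).
\]
So for every $k$ there is a tower $x_1,\dots,x_k$ such that $T=\langle x_1,\dots,x_k\rangle$ has class at least $2^{\lfloor(k-1)/(s+1)\rfloor}$.

Let $B_j$ be the normal closure of $x_j$ in $\langle x_1,\dots,x_j\rangle$. Then $T=B_1\cdots B_k$, and $B_i$ normalises $B_j$ for $i\leq j$. Let $M$ be the normal closure of $x_j$ in $K_j$, which is elementary abelian. The elements $x_1,\dots,x_j$ lie in a subgroup generated by $2j$ elements $z_1,\dots,z_{2j}$, each a $(q/p)$th power of an element of $K_j$. Hence
\[
B_j\leq\langle x_j\rangle[M,z_1]\cdots[M,z_{2j}].
\]
By Lemma \ref{lem:dedekind} and the commutativity of $\F[M]$, we have $\Delta(B_j)^e=0$ in $\F G/\fn$ for $e=q(2k+1)$. For $k=\sigma^q$, Lemma \ref{lem:growth} now gives
\[
2^{\lfloor(k-1)/(s+1)\rfloor}<\bigl(6q(2k+1)\bigr)^{qk/\sigma}.
\]
The logarithm of the right side is $O(k\sigma^{-1}\log\sigma)$, so this is false for large $\sigma$.
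\end{proof}

To have one element $b$ that works for all $s$ at once, we pass to the ultrapower $\Gamma$ of $G$. It is prime and of exponent $q$, and it is locally finite by (K1). Let $\cK$ be the family of subgroups of $\Gamma$ that are ultraproducts of finite subgroups of $G$. This family is directed by inclusion and covers $\Gamma$. If $K\in\cK$ is the ultraproduct of the groups $K^{(s)}$, let $V(K)$ be the ultraproduct of the sets $V(K^{(s)})$. Again $V(K)$ is closed under inversion and conjugation by $K$, and each of its elements has elementary abelian normal closure in $K$.

For a finite chain $K\leq K_1\leq\dots\leq K_r$ in $\cK$, the product $\langle V(K_1)\rangle\cdots\langle V(K_r)\rangle$ is a subgroup of $K_r$ normalised by $K$. A subgroup of $\Gamma$ will be called \emph{$K$-small} if it is normalised by $K$ and lies in such a product. An element is \emph{$K$-small} if it lies in a $K$-small subgroup. A statement holds for all \emph{sufficiently small} subgroups, or elements, if for some $K\in\cK$ it holds for all $K$-small ones. When $K\leq K'$, every $K'$-small subgroup is $K$-small, so finitely many such statements can be required at once. Any given element of $\Gamma$ normalises all sufficiently small subgroups.

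Let $\fn^*$ be the kernel of the natural homomorphism from $\F\Gamma$ to the ultrapower of $\F G/\fn$. By Lemma \ref{lem:faithful} it contains no element $g-1$ with $g\neq1$. Use Zorn's Lemma to enlarge it to an ideal that is maximal with this property, and let $A$ be the quotient of $\F\Gamma$ by that ideal. We regard $\Gamma$ as a group of units spanning $A$. From now on ring calculations take place in $A$, except in exponents.

Let $X$ be the set of all $b\in\Gamma$ such that
\[
(b-1)x(b-1)=0\quad\text{for all sufficiently small }x.
\]
This set contains $1$ and is closed under conjugation.

\begin{lem}\label{lem:basic}
Let $N$ be a nontrivial normal subgroup of $\Gamma$, and let $K\in\cK$.
\begin{enumerate}[\rm(i)]
\item Every nonzero ideal of $A$ contains $g-1$ for some $g\neq1$ in $N$. The algebra $A$ is prime, and for $u\neq0$ in $A$ we have $\Delta(N)u\neq0$ and $u\Delta(N)\neq0$.
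\item If $Q$ is $K$-small, then for all sufficiently small $P$ the group $Q$ normalises $P$ and $QP$ is $K$-small.
\item If $u\in\F K$ has nonzero image in $A$, then there are an elementary abelian $K$-small subgroup $M\leq N$ and $y\in M$ with $y^u\neq1$.
\item $X\neq\{1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) For a nonzero ideal $J$, the normal subgroup $N_J=\{g\mid g-1\in J\}$ is nontrivial by the choice of $A$, so it meets $N$ nontrivially. If $JJ'=0$, then $N_J\cap N_{J'}$ is abelian, so $J$ and $J'$ are not both nonzero. Thus $A$ is prime. The last claim follows because $\Delta(N)A=A\Delta(N)$ is a nonzero ideal.

(ii) If the chain for $Q$ ends at $K_r$, take $P$ to be $K_r$-small and concatenate the two chains.

(iii) By (i) there is $g\in N$ with $(g-1)u\notin\fn^*$. Applying the definition of $\fn$ in each coordinate, we find $K'\in\cK$ containing $K$ and $g$, and $x\in V(K')$ with $x^{(g-1)u}\neq1$. Take $y=[x,g]$ and $M=\langle y\rangle^{K'}$.

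(iv) Let $b\in\Gamma$ and $K'\in\cK$ have, as their $s$th coordinates, the element and the subgroup that Lemma \ref{lem:tower} provides for $s$. Then $b\neq1$. If $x$ is $K'$-small, then for almost all $s$ its $s$th coordinate is the product of a tower of some fixed length, and hence of a tower of length $s$, over the $s$th coordinate of $K'$. So $(b-1)x(b-1)\in\fn^*$.
\end{proof}

Let $Y$ be a finite subset of $X$, and let $P$ be a subgroup normalised by $Y$. Each $[P,b]$ with $b\in Y$ is normal in $P$, and the product of these subgroups is $[P,\langle Y\rangle]$. We denote this product by $[P,Y]$, and define an ideal of $\F[P]$ by
\[
I_Y=I_Y(P)=\Delta([P,Y])\F[P].
\]

\begin{lem}\label{lem:nilp}
If $Y\subseteq X$ is finite, then $I_Y(P)^{|Y|+1}=0$ for all sufficiently small $P$.
\end{lem}
\begin{proof}
Let $b=1+\beta\in Y$. For sufficiently small $P$ we have $\beta\F[P]\beta=0$, and in particular $b^{-1}=1-\beta$. Then for $x\in P$,
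\[
[x,b]-1=x^{-1}(1-\beta)(x\beta-\beta x)=\beta-x^{-1}\beta x.
\]
So $I_{\{b\}}\subseteq\F[P]\beta\F[P]$ has square zero. Finally, $I_Y=\sum_{b\in Y}I_{\{b\}}$.
\end{proof}

If $H$ normalises $Q$, we write $H^Q=H[Q,H]$ for the normal closure of $H$ in $HQ$.

\begin{lem}\label{lem:top}
Let $Y\subseteq X$ be finite, let $H=\langle Y\rangle$, and let $1\neq a\in H$. There are a subgroup $Q$ normalised by $H$ and an element $c\neq1$ of $\langle a\rangle^{HQ}$ such that, for all sufficiently small $P$, the group $HQ$ normalises $P$ and
\[
(c-1)(g-1)=(g-1)(c-1)=0\quad\text{for all }g\in H^{QP}.
\]
Moreover $c\in X$.
\end{lem}
\begin{proof}
The group $H$ is finite. Choose $K\geq H$ in $\cK$ so that Lemma \ref{lem:nilp} applies to every $K$-small subgroup $Q$. For such $Q$ we have $\Delta(H^Q)\subseteq\Delta(H)+\Delta([Q,Y])\F[H^Q]$, and so $\Delta(H^Q)^{|H|(|Y|+1)}=0$. Thus the class of $H^Q$ is bounded independently of $Q$. We can therefore choose $j$ as large as possible such that, for some $K$-small $Q$, there is
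\[
1\neq c\in\gamma_j(H^Q)\cap\langle a\rangle^{HQ}.
\]

For sufficiently small $P$, the group $HQ$ normalises $P$ and $QP$ is $K$-small. Let $g\in H^{QP}$, and suppose that $(c-1)(g-1)$ or $(g-1)(c-1)$ is nonzero. By Lemma \ref{lem:basic}(ii) and (iii), there are an elementary abelian subgroup $M$ normalised by $HQP$ and an element $y\in M$ such that $Q'=QPM$ is $K$-small and one of $[y,c,g]$ and $[y,g,c]$ is not $1$. But $[y,c]\in\gamma_j(H^{Q'})$ and $[y,g]\in H^{Q'}$. So both commutators lie in $\gamma_{j+1}(H^{Q'})\cap\langle a\rangle^{HQ'}$, contrary to the choice of $j$.

For the last claim, let $x\in P$. Then $xcx^{-1}\in H^{QP}$, and so $(c-1)x(c-1)=(c-1)(xcx^{-1}-1)x=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:sand}}\label{sec:sand}

The elements of $X$ are sandwiches only with respect to small elements. We must find one that is a sandwich with respect to its own conjugates.

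Let $m$ be the least positive integer for which there are a nonzero $u\in A$ and a nontrivial normal subgroup $N$ of $\Gamma$ satisfying one of the following.
\begin{itemize}
\item[(L)] $u(x-1)^m=0$ for all sufficiently small $x\in N$.
\item[(R)] $(x-1)^mu=0$ for all sufficiently small $x\in N$.
\end{itemize}
Such an integer exists, because $(x-1)^q=0$ for all $x\in\Gamma$.

\begin{lem}\label{lem:notpower}
The number $m$ is not one of $1,p,p^2,\dots$.
\end{lem}
\begin{proof}
Suppose that it is, so that $(x-1)^m=x^m-1$. Fix $N$ as in the definition of $m$. Let $\cL$ and $\cR$ be the sets of all $u\in A$ satisfying (L) and (R) respectively. They are ideals, because the set of $K$-small elements of $N$ is invariant under conjugation by $K$. At least one of them is nonzero.

We first show that both are nonzero. Suppose that $\cL\neq0=\cR$; the other case is symmetric. We construct $w_1,\dots,w_q\in\cL$ such that
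\[
1+w_j\in\Gamma,\qquad w_iw_j=0\ \text{ for }i\leq j,\qquad w_j\cdots w_1\neq0.
\]
Suppose that $w_1,\dots,w_{j-1}$ have been found, and put $w=w_{j-1}\cdots w_1$, with $w=1$ if $j=1$. Lemma \ref{lem:basic}(i), applied to the normal subgroup $\{g\mid g-1\in\cL\}$, gives $g$ with $g-1\in\cL$ and $(g-1)w\neq0$. Since $\cR=0$, for every $K\in\cK$ there is a $K$-small $x\in N$ such that $v=x^m$ satisfies $(v-1)(g-1)w\neq0$. Taking $K$ large enough, we also have $(g-1)(v-1)=0$, and $w_i(v-1)=0$ for $i<j$. Put $w_j=(v-1)(g-1)$. The second and third requirements then hold. From $(g-1)(v-1)=0$ we obtain $v^g=1+(v-1)g=v+w_j$ and $w_jv^{-1}=w_j$. Hence $1+w_j=v^gv^{-1}\in\Gamma$, which is the first requirement.

Now $h=(1+w_1)\cdots(1+w_q)=1+w_1+\dots+w_q$ lies in $\Gamma$, and $(h-1)^q=w_q\cdots w_1\neq0$. This contradicts $h^q=1$.

So $\cL$ and $\cR$ are nonzero, and by Lemma \ref{lem:basic}(i) there is $g\neq1$ with $g-1\in\cL\cap\cR$. For some $K\in\cK$, therefore, $g$ commutes with $x^m$ for every $K$-small $x\in N$. There is such an $x$ with $(x-1)^{m-1}(g-1)\neq0$: this is trivial if $m=1$, and otherwise follows from the minimality of $m$. By Lemma \ref{lem:basic}(ii) and (iii), there is an element $y$ of an elementary abelian subgroup of $N$ normalised by $x$ and $g$, such that $xy$ is $K$-small and $y^{(x-1)^{m-1}(g-1)}\neq1$. However,
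\[
y^{(x-1)^{m-1}}=y^{1+x+\dots+x^{m-1}}=x^{-m}(xy)^m
\]
commutes with $g$, a contradiction.
\end{proof}

The rest of the argument uses only the minimality of $m$, Lemma \ref{lem:basic}(i), (ii) and (iv), and Lemmas \ref{lem:nilp}--\ref{lem:notpower}. These statements are all symmetric between left and right, so we may assume that (L) holds. After replacing $N$ by $N\cap\langle X\rangle$, we fix $u\neq0$, a nontrivial normal subgroup $N\leq\langle X\rangle$ of $\Gamma$, and $K_0\in\cK$ such that
\begin{equation}\label{eq:u}
u(x-1)^m=0\quad\text{for all $K_0$-small }x\in N.
\end{equation}

From now on $P$ always denotes a subgroup of $N$. Let $E=E(P)$ be the ideal of $\F[P]$ generated by the elements $(y-1)^{m-1}$ with $y\in P$. These elements are permuted by conjugation, so they also generate $E$ as a right ideal. Since $m\geq2$, the minimality of $m$ shows that for every $v\neq0$ in $A$ and every $K\in\cK$ there is a $K$-small $y\in N$ with $v(y-1)^{m-1}\neq0$. Repeating this and using Lemma \ref{lem:basic}(ii), we obtain the following.
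\begin{equation}\label{eq:dense}
\text{If $k\geq1$ and $vE(P)^k=0$ for all sufficiently small $P$, then $v=0$.}
\end{equation}

Let $D=D(P)$ be the span in $A$ of the normaliser of $P$ in $\Gamma$. If $g$ normalises $P$, then $g^{-1}Eg=E$ and $g^{-1}I_Yg=I_{Y^g}$. In particular $DE=ED$. Also, by writing an element $v\in A$ as a linear combination of elements of $\Gamma$, we see that for each finite $Y\subseteq X$ there is a finite $Y'\subseteq X$ with
\begin{equation}\label{eq:left}
vI_Y^{\,j}D\subseteq I_{Y'}^{\,j}D\quad\text{for all $j$ and all sufficiently small }P.
\end{equation}
Here and below $I_Y^0=\F[P]$.

For $j\geq0$, let $\cF_j$ be the set of all $v\in A$ with the following property: for each finite $Y\subseteq X$ there is a finite $Y'\subseteq X$ such that
\[
vI_Y^{\,j}E\subseteq I_{Y'}^{\,j+1}D\quad\text{for all sufficiently small }P.
\]
This set is a subspace, because $I_{Y'}$ increases with $Y'$. By the preceding paragraph it is closed under multiplication on either side by elements of $\Gamma$. So it is an ideal of $A$.

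\begin{lem}\label{lem:F}
Each of the ideals $\cF_j$ is nonzero.
\end{lem}
\begin{proof}
We begin with $j=0$. By Lemma \ref{lem:notpower} there is $i$ with $0<i<m$ and $\binom{m}{i}\neq0$ in $\F$. In the commutative polynomial ring $\F[\xi,\eta]$ we have
\begin{equation}\label{eq:poly}
(\xi+\eta+\xi\eta)^m\,\xi^{m-1-i}\eta^{i-1}\equiv\binom{m}{i}\xi^{m-1}\eta^{m-1}\pmod{\xi^m,\eta^m}.
\end{equation}
Indeed, every monomial on the left has degree at least $2m-2$, and $\xi^{m-1}\eta^{m-1}$ is the only such monomial divisible by neither $\xi^m$ nor $\eta^m$.

Choose a $K_0$-small $x\in N$ with $v=u(x-1)^{m-1}\neq0$, and a finite $Y'\subseteq X$ with $x\in\langle Y'\rangle$. Let $P$ be sufficiently small and let $y\in P$. Then $x$, $y$ and $xy$ are all $K_0$-small elements of $N$. In the algebra $B=\F[\langle x\rangle P]$, the elements $x$ and $y$ commute modulo the ideal $I_{Y'}B$. Putting $\xi=x-1$ and $\eta=y-1$ in \eqref{eq:poly} gives
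\[
(x-1)^{m-1}(y-1)^{m-1}\in(x-1)^mB+(y-1)^mB+(xy-1)^mB+I_{Y'}B.
\]
Multiply on the left by $u$. By \eqref{eq:u} we obtain $vE\subseteq uI_{Y'}D$, and then \eqref{eq:left} shows that $v\in\cF_0$.

Now suppose that $\cF_j\neq0$. By Lemma \ref{lem:basic}(i), the normal subgroup $\{g\in N\mid g-1\in\cF_j\}$ of $\Gamma$ is nontrivial. By the minimality of $m$, it contains a $K_0$-small element $x$ with $v=u(x-1)^{m-1}\neq0$. We show that $v\in\cF_{j+1}$.

Let $Y\subseteq X$ be finite. We may enlarge $Y$ so that it is invariant under conjugation by $x$. Let $P$ be sufficiently small and write $I=I_Y(P)$, so that $x$ normalises $I$. For $r=1+\rho\in[P,Y]$, the element $rx$ of $N$ is $K_0$-small. So \eqref{eq:u} gives
\[
0=u(rx-1)^m=u\bigl((x-1)+\rho x\bigr)^m.
\]
Expand the $m$th power. The term without $\rho$ is annihilated by $u$. The terms in which $\rho$ occurs at least twice lie in $I^2\F[\langle x\rangle]$. The other terms are $(x-1)^{m-1-k}\rho x(x-1)^k$ for $0\leq k<m$, and those with $k\geq1$ lie in $I(x-1)\F[\langle x\rangle]$. Hence
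\[
v\rho\in u\bigl(I(x-1)+I^2\bigr)\F[\langle x\rangle].
\]
Since $x-1\in\cF_j$, there is a finite $Y'$ with $Y\subseteq Y'\subseteq X$ and $(x-1)I^jE\subseteq I_{Y'}^{\,j+1}D$ for all sufficiently small $P$. The space $I^{j+1}E$ is the sum of the spaces $\rho I^jE$, and $x$ normalises $I^jE$. Therefore
\[
vI^{j+1}E\subseteq u\bigl(I(x-1)I^jE+I^{j+2}\bigr)D\subseteq uI_{Y'}^{\,j+2}D.
\]
Another application of \eqref{eq:left} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sand}]
As $A$ is prime, Lemma \ref{lem:F} shows that the ideal $\cF_t\cdots\cF_1\cF_0$ is nonzero. So it contains $a-1$ for some $a\neq1$ in $N$. Write $a-1$ as a finite sum of products $v_t\cdots v_1v_0$ with $v_j\in\cF_j$. Apply the defining properties of $v_0,v_1,\dots,v_t$ in turn, using $DE=ED$. This gives a finite $Y\subseteq X$ such that
\begin{equation}\label{eq:a}
(a-1)E^{t+1}\subseteq I_Y^{\,t+1}D\quad\text{for all sufficiently small }P.
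\end{equation}
Enlarge $Y$ so that $a\in H=\langle Y\rangle$, and take $Q$ and $c$ from Lemma \ref{lem:top}. We claim that
\begin{equation}\label{eq:c}
(c-1)b_1\cdots b_t(c-1)=0\quad\text{for all }b_1,\dots,b_t\in X.
\end{equation}

Put $g=b_1\cdots b_t$ and $Z=\{b_1,\dots,b_t\}$, and let $P$ be sufficiently small. The subgroup $R=P\cap H^{QP}$ is normal in $HQP$ and contains $[P,Y]$. So the ideal $J=\Delta(R)\F[P]$ of $\F[P]$ contains $I_Y$ and is normalised by $HQ$. Lemma \ref{lem:top} gives $(c-1)J=0$. Since $c\in\langle a\rangle^{HQ}$, we have $c-1\in\F[HQ](a-1)\F[HQ]$, and so \eqref{eq:a} yields
\[
(c-1)E^{t+1}\subseteq J^{t+1}D.
\]
The element $g$ acts trivially on $P/[P,Z]$, so $gJg^{-1}\subseteq J+I_Z$. By Lemma \ref{lem:nilp} we have $I_Z^{\,t+1}=0$, and hence $gJ^{t+1}g^{-1}\subseteq(J+I_Z)^{t+1}\subseteq J$. Consequently
\[
(c-1)g(c-1)E^{t+1}\subseteq(c-1)gJ^{t+1}D\subseteq(c-1)JgD=0.
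\]
This holds for all sufficiently small $P$, so \eqref{eq:c} follows from \eqref{eq:dense}.

Now let $c_1,\dots,c_r$ be conjugates of $c$ in $\Gamma$, with $r\leq t$. They lie in $X$, and \eqref{eq:c} holds for each of them in place of $c$. A product of $r+1$ factors from $c_1-1,\dots,c_r-1$ has two equal factors with fewer than $t$ factors between them. Expanding the factors in between, and recalling that $1\in X$, we see that the product is zero. So $\Delta(\langle c_1,\dots,c_r\rangle)^{r+1}=0$, and $\langle c_1,\dots,c_r\rangle$ has class at most $r$. Thus $c\neq1$ is a $t$-sandwich in $\Gamma$. The existence of such an element is a first order statement, so it also holds in $G$.
\end{proof}

\section{From groups back to $Z$: proofs of Theorems \ref{thm:G} and \ref{thm:S}}

For a locally finite variety $\mathbb{V}$ of groups or semigroups, let $\mathbb{V}^{(d)}$ be the variety defined by the identities of $\mathbb{V}$ in at most $d$ variables. Its $d$-generator members lie in $\mathbb{V}$, and it is finitely based by a theorem of Birkhoff \cite{bir}.

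\begin{proof}[Proof of Theorem \ref{thm:G}]
Suppose that (1) fails. Then for each $d$ there is an infinite finitely generated group of exponent dividing $n$ whose $d$-generator subgroups are finite. By (K1), this group has a least subgroup of finite index. That subgroup is infinite and finitely generated, and has no nontrivial finite quotient. It therefore has an infinite simple quotient $G_d$, and the $d$-generator subgroups of $G_d$ are again finite.

By (K1) the ultraproduct of the $G_d$ is locally finite, and by Lemma \ref{lem:reduce} it is a prime $p$-group. By Theorem \ref{thm:sand} it contains a $3$-sandwich other than $1$, and hence so does some $G_d$. As $G_d$ is simple, (K4) shows that it is locally nilpotent. Being finitely generated and periodic, it is then finite. This contradiction proves (1).

With $d\geq1$ as in (1) we have $\mathbb{K}_n^{(d)}=\mathbb{K}_n$, which proves (2). Finally, a locally finite variety of groups has finite exponent, so it lies in one of the finitely based locally finite varieties $\mathbb{K}_n$.
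\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
Let $\mathbb{V}$ be a locally finite variety of semigroups. The semigroup $S(\bz_\infty)$ satisfies no nontrivial identity $\bz_k\approx\bw$. So if it lies in $\mathbb{V}$, then $\mathbb{V}$ is inherently nonfinitely based by (K5).

Suppose that $S(\bz_\infty)\notin\mathbb{V}$. Some identity of $\mathbb{V}$ then fails in $S(\bz_\infty)$, and so has a substitution instance that equates a factor of a Zimin word with a different word. Multiplying on both sides, we obtain an identity $\bz_k\approx\bw$ of $\mathbb{V}$ with $\bw\neq\bz_k$. The variety $\mathbb{V}$ also satisfies $x^i\approx x^{i+n}$ for some $i,n\geq1$. For large $d$, both identities hold in $\mathbb{V}^{(d)}$. The groups in $\mathbb{V}^{(d)}$ have exponent dividing $n$, and their $d$-generator subgroups are finite. So for large $d$ they are locally finite, by Theorem \ref{thm:G}. Now (K5) shows that the finitely based variety $\mathbb{V}^{(d)}$, which contains $\mathbb{V}$, is locally finite.
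\end{proof}

We finish with the analogue of Theorem \ref{thm:G} for $n$-Engel groups, that is, for groups satisfying $[x,y,\dots,y]\approx1$ with $n$ occurrences of $y$.

\begin{cor}
For every $n$ there is a number $d$ such that every $n$-Engel group whose $d$-generator subgroups are nilpotent is locally nilpotent.
\end{cor}
\begin{proof}
By Burns and Medvedev \cite{burmed}, there are positive integers $k$ and $e$, depending only on $n$, such that all nilpotent $n$-Engel groups satisfy $[x_1^e,\dots,x_k^e]\approx1$. Choose $d\geq k$ large enough for Theorem \ref{thm:G}(1) with exponent $e$. Let $G$ be a finitely generated $n$-Engel group whose $d$-generator subgroups are nilpotent. The subgroup $G^e$ generated by the $e$th powers is nilpotent. The $d$-generator subgroups of $G/G^e$ are finite, so $G/G^e$ is a finite Engel group, and is nilpotent by Zorn's theorem. Thus $G$ is a finitely generated soluble Engel group, and it is nilpotent by Gruenberg's theorem. For these last two theorems see \cite[\S12.3]{rob}.
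\end{proof}

\end{document}
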